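\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tg}{\mathbf t}
\DeclareMathOperator{\sgn}{sgn}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Blow-up Rates of Curve Shortening Flow with Interacting Loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Type II singularities of closed immersed plane curves under the curve shortening flow, without symmetry or convexity assumptions. Suppose that the curvature is at most a multiple of the Angenent--Vel\'azquez rate. We show that the square of their ratio has a limit, and that the limits which occur form an explicit dense set of rational numbers in $[1,\infty)$. We also construct closed solutions with curvature $(T-t)^{-1/2}|\log(T-t)|^{\beta+o(1)}$, for a dense set of exponents $\beta>0$.
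\end{abstract}

\maketitle

\section{Introduction}

A family of closed immersed plane curves $M_t=X(S^1,t)$ solves the curve shortening flow (CSF) if
\begin{equation}
\p_tX=\ka N .
\end{equation}
Here $N$ is the rotation by $\pi/2$ of the unit tangent $\tg=(\cos\theta,\sin\theta)$, and $\ka=\theta_s$ is the signed curvature. Let $T$ be the first singular time. Throughout the paper we write $\ka_{\max}=\max_{M_t}|\ka|$ and
\[
\sigma=T-t,\qquad \tau=\log(1/\sigma),\qquad \ell=\log\tau .
\]
The singularity is of Type I if $\sigma\ka_{\max}^2$ is bounded, and of Type II otherwise.

Embedded curves shrink to round points by the theorems of Gage--Hamilton \cite{GH} and Grayson \cite{Gr}. For immersed curves, Angenent \cite{A3} and Altschuler \cite{Al} showed that suitable blow-ups of a Type II singularity converge to the Grim Reaper. This identifies the model but not its scale. In 1995, Angenent and Vel\'azquez \cite{AV} found the scale for a class of symmetric locally convex curves, such as a cardioid with one small loop:
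\begin{equation}\label{eq-AV}
\ka_{\max}=(1+o(1))\sqrt{\ell/\sigma}.
\end{equation}

Several loops may also collapse at the same point. Angenent et al.\ \cite{A+} gave examples, asked which configurations can vanish in a singularity, and conjectured heat polynomial asymptotics for one family. Coiculescu and Schwartz \cite{CS} found the limiting shape of certain symmetric figure-eights, and the recent preprint \cite{NH} shows that limit curves have no hairs. To our knowledge, \eqref{eq-AV} is the only Type II rate for closed curves proved in the literature. This leaves open which rates are possible. In particular, is \eqref{eq-AV} universal among singularities that are only logarithmically faster than Type I?

We show that it is not, and we determine exactly what can happen at the scale \eqref{eq-AV}. The answer is combinatorial.

\begin{definition}
A \emph{balanced walk} is a sequence of real numbers $(b_0,\dots,b_m)$, $m\ge0$, such that $b_0+\dots+b_m=0$ and
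\[
b_j-b_{j-1}=\sgn(b_j+\dots+b_m)\in\{\pm1\}\qquad\text{for }1\le j\le m .
\]
Let $\mathcal E$ be the set of all last entries $b_m$ of balanced walks, and let
\[
\mathcal S=\{1\}\cup\big\{|\lambda-\lambda'|^{-1}:\ \lambda,\lambda'\in\mathcal E,\ 0<|\lambda-\lambda'|<1\big\}.
\]
\end{definition}

For example, $(0)$, $(-\frac12,\frac12)$ and $(\frac13,-\frac23,\frac13)$ are balanced. Hence $\frac65,\frac32,2,3,6\in\mathcal S$. Our main results are the following.

\begin{theorem}\label{thm-main}
Let $M_t$ be a closed immersed solution of the CSF with a Type II singularity at which $\ka_{\max}=O(\sqrt{\ell/\sigma})$. Then
\[
\lim_{t\to T}\ \frac{(T-t)\,\ka_{\max}^2}{\log\log\frac1{T-t}}
\]
exists and belongs to $\mathcal S$. Conversely, every element of $\mathcal S$ is the value of this limit for some closed immersed solution. The set $\mathcal S$ consists of rational numbers and is dense in $[1,\infty)$.
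\end{theorem}

\begin{theorem}\label{thm-rates}
For each $\lambda\in\mathcal E\cap(0,1)$ there is a closed immersed solution of the CSF with
\[
\ka_{\max}=(T-t)^{-1/2}\,|\log(T-t)|^{\beta+o(1)},\qquad \beta=\frac{1-\lambda}{2\lambda}.
\]
These exponents are dense in $(0,\infty)$, and they include $\frac12$ and $1$.
\end{theorem}

\begin{remark}[\textit{Scope}]
We do not classify the singularities faster than \eqref{eq-AV}, and we do not know whether $\mathcal S$ contains every rational number above $1$. The rates in Theorem \ref{thm-rates} may be compared with the degenerate neckpinches of mean curvature flow \cite{AV2}, whose rates form a discrete set.
\end{remark}

\noindent\textit{Discussion of the proof}: Near a Type II singularity the curve is a chain of almost straight sheets joined by thin loops. Our key tool is the functional
\[
J=\int\ka_\theta^2-\ka^2\,d\theta .
\]
It appears in \cite{GH,DHS} for closed convex curves. B.~Choi, K.~Choi and Daskalopoulos \cite{CCD} used it on the interval $(0,\pi)$, controlling the boundary terms, to prove that a convex curve in a strip converges to the Grim Reaper of the same width. In Section \ref{sec-J} we give a local, scale invariant version of their argument. It shows that the end of a loop is close to a Grim Reaper of known size at \emph{every} late time.

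With this we compute the rate at which each loop pulls its two sheets together. The slopes of the sheets behave like beads on a line, joined by strings of common length $\pi/2\ell$. This is a sweeping process in the sense of Moreau \cite{Mo}. Its self-similar states are unions of balanced walks. A taut string gives a loop which obeys \eqref{eq-AV}, and a slack string gives a loop with larger curvature.

Section \ref{sec-pre} sets up the chains. The decomposition by critical points of $|X|$, and its terminology, follow the work of Choi--Seo--Su--Zhao \cite{CSSZ} on ancient solutions. Section \ref{sec-decay} shows that the sheets are very nearly straight. Section \ref{sec-int} derives the law of motion of the slopes and proves their convergence. Section \ref{sec-con} constructs the examples by shooting in finitely many unstable directions, as in \cite{AV2}.

\section{Preliminaries and Curvature Estimates}\label{sec-pre}

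\subsection{Balanced walks}

\begin{lemma}\label{lem-walk}
The negative and the reversal of a balanced walk are balanced. The set $\mathcal E$ consists of rational numbers and is dense in $\R$.
\end{lemma}

\begin{proof}
The first claim follows from $\sum b_j=0$, and so does $(m+1)b_m\in\mathbb Z$.

Given $\lambda>0$, set $v_1=S_1=\lambda$, $v_{k+1}=v_k-\sgn S_k$ and $S_{k+1}=S_k+v_{k+1}$. If $S_k$ is the first zero of this sequence, then $(v_k,\dots,v_1)$ is balanced. Suppose that $[\lambda,\lambda']\subset(0,\infty)$ misses $\mathcal E$. By induction on $k$, the sign of $S_k$ is constant on this interval and $S_k(\lambda')-S_k(\lambda)=k(\lambda'-\lambda)$.

Let $k_1<k_2<\cdots$ be the indices with $S_{k-1}S_k<0$, and let $u_i=|v_{k_i}(\lambda)|$. Summing the recursion between two sign changes gives $|k_{i+1}-k_i-2u_i|<1$ and $u_{i+1}<u_i+1$. The negative one of $S_{k_i-1},S_{k_i}$ is still negative at $\lambda'$, so $u_i\ge(k_i-1)(\lambda'-\lambda)$. Thus $k_i$, and hence $u_i$, grows exponentially. This contradicts $u_{i+1}<u_i+1$.
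\end{proof}

This proves the assertions about rationality and density in both theorems.

\subsection{Evolution equations and barriers}
Set $\square=\p_t-\p_s^2$. Then
\[
\square X=0,\qquad\square\theta=0,\qquad\square(|X-X_0|^2+2t)=0,
\]
and the functions $\ka$, $\la X,\tg\ra$ and $\sin(\theta-\theta')$, for constant $\theta'$, solve $\square f=\ka^2f$. We use the following standard facts.
\begin{itemize}
\item Sturm's theorem \cite{A1}. A nontrivial solution of $\square f=\ka^2f$, on a closed curve or on an arc with nonzero boundary values, has finitely many zeros at positive times. Their number does not increase, and it drops at each multiple zero.
\item The total curvature $\int|\ka|\,ds$ does not increase \cite{Al}. We fix a bound $\Lambda$ for it. The length in any ball of radius $r$ is then at most $C\Lambda r$.
\item A graphical solution with bounded slope satisfies interior estimates for $\ka$ and its derivatives \cite{EH}. They are proportional to the oscillation of the slope.
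\item Huisken's formula \cite{H1}. With $z=|X|^2/\sigma$, $\rho=(4\pi\sigma)^{-1/2}e^{-z/4}$ and $\ka_*=-\la X,N\ra/2\sigma$,
\begin{equation}\label{eq-huisken}
\frac d{dt}\int f\rho\,ds=\int\big(\square f-f(\ka-\ka_*)^2\big)\rho\,ds .
\end{equation}
\end{itemize}
Since $\square z=(z-2)/\sigma$ and $z_s^2\le4z/\sigma$, for $0\le\mu<1$ we have
\begin{equation}\label{eq-gauss}
\square\Psi\ge\frac{1-\mu}{2\sigma}\Psi,\qquad\text{where }\Psi=\sigma^{-1/2}e^{\mu z/4}.
\end{equation}

\begin{lemma}\label{lem-barrier}
Let $\square f\le0$ on an evolving arc during $[t',t'']$, where $t''-t'\le d^2$. Let $\mathcal A=\{\,||X|-r|<h\}$, where $r=0$ or $r-h\ge d$, and assume that the ends of the arc never lie in $\mathcal A$. Suppose that $f\le H$ in $\mathcal A$, and that $f\le\eta$ in $\mathcal A$ at time $t'$, with $H,\eta\ge0$. Then $f\le\eta+CHe^{-h/2d}$ wherever $||X|-r|\le h/2$.
\end{lemma}

\begin{proof}
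We have $|X|_s^2\le1$ and $-|X|^{-1}\le\square|X|\le0$. Hence
\[
\eta+He^{2(t-t')/d^2}\,\frac{\cosh((|X|-r)/d)}{\cosh(h/d)}
\]
is a supersolution in $\mathcal A$, and it dominates $f$ on the parabolic boundary.
\end{proof}

\subsection{Chains}
A \emph{chain} is an evolving component of the immersed curve $M_t\cap B_{r_0}$ on which the critical points of $|X|$ are nondegenerate and constant in number. The local minima are \emph{knuckles} and the local maxima are \emph{tips}. The tips divide the chain into \emph{sheets}, and each knuckle divides its sheet into two \emph{half-sheets}. The arc between consecutive knuckles is a \emph{finger}.

An open chain has sheets $0,\dots,n$, and finger $j$ joins the knuckles $j-1$ and $j$. In a closed chain the indices lie in $\mathbb Z/n$. Let $\theta_j$ be the tangent angle at knuckle $j$. Let $L_j$ be the value of $|X|$ at tip $j$, and let $e_j=\pm1$ be the sign of $\ka$ there. We set
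\[
Y_j=\frac{L_j}{\sqrt\sigma},\qquad \delta_j=e_j(\theta_j-\theta_{j-1})-\pi,\qquad A_j=\frac12\int_{\text{finger }j}X\wedge dX ,
\]
and $Y_{\min}=\min_jY_j$. Each $L_j$ is decreasing. The \emph{head} of finger $j$ is its part in $\{|X|\ge L_j/2\}$.

\begin{prop}\label{prop-chain}
Assume that the singularity is of Type II, or that $M_t$ does not shrink to a point. Take any point as the origin. For some $r_0>0$ and all $t$ near $T$, the curve $M_t\cap B_{r_0}$ is a finite union of chains with the following properties.

The knuckles lie in $B_{\sqrt{2\sigma}}$, and $L_j\to0$, $Y_j\to\infty$. There are times $\tau_i\in[i,i+1]$ at which the sheets, scaled by $\sigma^{-1/2}$, approach lines through the origin in $C^1_{\rm loc}$.
\end{prop}

\begin{proof}
By Sturm's theorem, the zeros of $\la X,\tg\ra$ are eventually simple and constant in number. The quantity $|X|^2-2\sigma$ increases along local minima of $|X|$ and decreases along local maxima. So each critical value has a limit, and we take $r_0$ smaller than the nonzero limits. The remaining minima satisfy $z<2$, and the maxima satisfy $z>2$.

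By \eqref{eq-huisken} we can choose $\tau_i$ with $\sigma\int(\ka-\ka_*)^2\rho\,ds\to0$. The rescaled arcs then subconverge in $C^1_{\rm loc}$ to complete self-shrinking curves (compare \cite{Su}). These are lines through the origin or bounded Abresch--Langer curves \cite{AL}.

In the second case, the length bound forces the whole curve to approach a closed shrinker. Up to rotation, only finitely many of these have total curvature at most $\Lambda$. The rescaled curve then has bounded size at $\tau_{i+1}$, so it is close to a closed shrinker again, and so on. By continuous dependence on $C^1$ data \cite{A2}, the curve shrinks to a point at the Type I rate, which we have excluded.

So only lines occur, and $Y_j(\tau_i)\to\infty$. Since $L_j$ decreases, $Y_j\to\infty$.
\end{proof}

We call these chains \emph{collapsing}. For them, $o(1)$ refers to $t\to T$. To construct examples, we need the same estimates for a second kind of chain, which we now describe.

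\subsection{Prepared chains}\label{sec-prepared}
Let $b^*=(b_0^*,\dots,b_n^*)$, $n\ge1$, be formed by writing balanced walks one after another, so that each jump from one walk to the next has size in $(0,1)$. Put $e_j=\sgn(b_j^*-b^*_{j-1})$. We call $j$ \emph{taut} if $j-1$ and $j$ belong to the same walk, and \emph{slack} otherwise. At least one index is taut.

For Theorem \ref{thm-rates} we make one modification. We take a walk ending with $b^*_{n-2}=-\lambda$, followed by two copies of the walk $(0)$. We put $e_{n-1}=1$, $e_n=-1$ and $q=1/\lambda$. Finger $n$ is slack, and we call it the \emph{long finger}.

Let $\theta_j^0=\pi(e_1+\dots+e_j)$. Fix $t_0<T$ with $\tau_0$ large. Draw lines with directions
\[
\theta_j^0+\frac\pi{2\ell_0}(b_j^*+\zeta_j)
\]
at signed distances $c_j$ from the origin, where $\zeta_j$ is constant on each walk. Join the lines $j-1$ and $j$ by a tangent circular arc which turns by $e_j(\pi+\delta_j)$ and reaches the distance $L_j$. Continue the first and last lines to $\p B_2$, and join them outside $B_2$ by an arc of uniformly bounded length and curvature.

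This gives a closed $C^{1,1}$ curve. It depends continuously on $p=(\zeta,c,L)$, in the open set where the construction is possible. Its flow is smooth for $t>t_0$ and depends continuously on $p$ \cite{A2}.

Fix a small $\e_0>0$, depending only on $b^*$. We call $(p,t_1)$, with $t_0\le t_1<T$, \emph{admissible} if the flow exists on $[t_0,t_1]$, if $M_t\cap B_1$ is a chain with $n$ tips, and if throughout this interval:
\begin{itemize}
\item[(B1)] $|\frac{2\ell}\pi(\theta_j-\theta_j^0)-b_j^*|<\e_0$ for all $j$.
\item[(B2)] $\ell<Y_j^2<\ell^2$, except for the long finger. For that finger, $\tau^{q-1-\e_0}<Y_n^2<\tau^{q-1+\e_0}$ and $|\delta_n|<\ell^{-2}$.
\item[(B3)] The knuckles lie in $B_{\sqrt\sigma/\ell}$, and $\sqrt\sigma|\ka|<1/\ell$ on $\{z\le\ell/16\}$.
\end{itemize}
Let $\Phi(p,t_1)$ be the list of the following quantities at time $t_1$:
\begin{itemize}
\item for each walk, the sum of $\theta_j-\theta_j^0$ over its indices;
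\item for each knuckle, its signed distance from the origin;
\item for each finger, $e_jA_j-\pi\sigma$.
\end{itemize}
If there is a long finger, we replace the sum for the last walk by $\delta_n-\tau_1^{1-q}$. Thus $\Phi$ and $p$ have equally many components.

We call the chain \emph{prepared} if $(p,t_1)$ is admissible and $\Phi(p,t_1)=0$. For prepared chains, $o(1)$ refers to $\tau_0\to\infty$, and all estimates are uniform in $p$, $t_1$ and $t$. If an argument below starts at a time $t'<t_0$, we start it at $t_0$ instead and set $\theta_j(t')=\theta_j(t_0)$. This is possible because at time $t_0$ each finger consists of two segments and a cap of size $o(L_j)$ between their lines.

\subsection{Curvature bounds on the sheets}

\begin{lemma}\label{lem-sheet}
Consider a collapsing or prepared chain. For each fixed $K$, a sheet scaled by $\sigma^{-1/2}$ is $o(1)$-close in $C^1$ to a diameter of $B_K$. The angles $\theta_j$ change by $o(1)$ over bounded intervals of $\tau$.

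Moreover, fix $\e>0$ and consider a half-sheet of sheet $j$ whose outer end is at distance $L$. At its points with $|X|\le(1-\e)L$ we have, as $r=\max\{|X|,\sqrt\sigma\}\to0$,
\[
\theta=\theta_j(T-r^2)+o(1),\qquad\sqrt\sigma|\ka|+\sigma|\ka_s|=o(1).
\]
\end{lemma}

\begin{proof}
The oscillation of $\theta$ on a sheet is at most $\Lambda$. So Lemma \ref{lem-barrier} applies to $\pm(\theta-\theta')$ with $H=\Lambda+1$, as long as $|\theta-\theta'|\le1$ at one point of the sheet. In both uses below, its conclusion preserves this condition.

Start at a time $t'$ at which the sheet is close to a line. By Proposition \ref{prop-chain} or (B3), every unit interval of $\tau$ contains such a time. Apply Lemma \ref{lem-barrier} to the angle and to the signed distance from the line, in a ball of radius $h=Kd$, where $d=\sqrt{\sigma'}$ and $K\to\infty$ slowly. The tips stay outside this ball for any bounded interval of $\tau$. This gives the first assertions.

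Next let $r/\sqrt\sigma\to\infty$. Fix $K$, and take $d=r/K$, $t'=T-d^2$ and $h=\e r$. At time $t'$, the half-sheet has the angle $\theta_j(T-r^2)+o(1)$ in $B_{2r}$. Its two ends stay outside $\mathcal A$ until time $t$. So Lemma \ref{lem-barrier} gives the same angle up to an error $o(1)+Ce^{-\e K/2}$. Now let $K\to\infty$.

In both cases, the curvature bounds follow from interior estimates.
\end{proof}

For a prepared flow, the same argument with $r=1/2$ bounds $\ka$ on $\p B_{1/2}$. By the maximum principle, the arc outside $B_{1/2}$ keeps bounded curvature during the short time $T-t_0$, and it hardly moves in $C^1$.

\begin{corollary}\label{cor-heads}
Under the assumptions of Proposition \ref{prop-chain}, there are finitely many collapsing fingers, and at least one, such that $\sqrt\sigma|\ka|\le1/2$ outside their heads for $t$ near $T$.
\end{corollary}

\begin{proof}
Lemma \ref{lem-sheet} gives such a bound near every point of the plane. Cover the convex hull of $M_0$ by finitely many of these neighborhoods. There is at least one finger because $\ka_{\max}\ge(2\sigma)^{-1/2}$.
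\end{proof}

For $\sqrt\sigma\le r\le L_j$, let $\Delta_j(r)$ be the increase of the polar angle $\phi$ along finger $j$ between its two points with $|X|=r$.

\begin{lemma}\label{lem-parallel}
For collapsing and prepared chains, $\delta_j=o(1)$ and $\Delta_j(\sqrt\sigma)=e_j\delta_j+o(1)$.
\end{lemma}

\begin{proof}
Along the finger, $\theta-\phi$ meets $\frac\pi2+\pi\mathbb Z$ only at the tip. So between the two points with $|X|=\sqrt\sigma$ it changes by $e_j\pi+o(1)$. This gives the second claim. For prepared chains the first claim follows from (B1).

Let the chain be collapsing. Fix a large $K$ and a late time $t'$, and put $r=K\sqrt{\sigma'}$. At time $t'$, the finger is close to two rays in $B_{3r}$. Let $X_0$ be a point of the finger at a later time, with $r/2\le|X_0|\le2r$. The minimum principle for $|X-X_0|^2+2t$ shows that $X_0$ lies within $\sqrt{2\sigma'}$ of the finger at time $t'$. Hence it lies within $2r/K$ of the two rays.

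At the time when $L_j=r$, the part of the finger outside $B_{r/2}$ is connected. Its two ends have moved continuously, so each is still near its own ray. Thus the rays make an angle $O(1/K)$.

It follows that the two points of the finger at any radius $r\in[\sqrt\sigma,L_j]$ are $o(r)$ apart. Since $\Delta_j$ is continuous and $\Delta_j(L_j)=0$, we obtain $\Delta_j=o(1)$.
\end{proof}

\section{Decay Estimates}\label{sec-decay}

From now on, a collapsing chain is assumed to have at least one tip and to satisfy
\begin{equation}\label{eq-slow}
Y_{\min}^2\le C\ell .
\end{equation}
This holds under the hypothesis of Theorem \ref{thm-main}, since $L_j\le\int_t^T\ka_{\max}\,dt'$. We define $R(\tau)$ by
\[
R^2=\inf_{\tau'}\Big(Y_{\min}^2(\tau')+\frac{|\tau-\tau'|}{100}\Big)\quad\text{(collapsing)},\qquad R^2=\ell\quad\text{(prepared)}.
\]
In both cases $R\to\infty$, $R\le Y_{\min}$ and $|dR^2/d\tau|\le\frac1{100}$. We put $\omega=e^{-R^2/100}$ and call $\{z\le R^2/16\}$ the \emph{core}.

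\begin{prop}\label{prop-core}
In the core, $\sqrt\sigma|\ka|\le C\omega^2$ and $|\theta-\theta_j|\le C\omega$ on sheet $j$. This part of the sheet lies within $C\omega\sqrt\sigma$ of the line through the origin with direction $\theta_j$. Moreover, $|d\theta_j/d\tau|\le C\omega$.
\end{prop}

\begin{proof}
On $\{z\le R^2/4\}$, Lemma \ref{lem-sheet} gives $\square|\ka|\le o(1)\sigma^{-1}|\ka|$. By \eqref{eq-gauss}, the function $C\sigma^{-1/2}e^{(z-R^2/4)/8}$ is a supersolution of this inequality. It dominates $|\ka|$ on the parabolic boundary, which proves the curvature bound. Interior estimates for $\square\ka=\ka^3$ then give $\sigma|\ka_s|\le C\omega^2$ at the knuckles. Along a knuckle,
\[
\Big|\frac d{dt}|X|\Big|\le|\ka|,\qquad\frac{d\theta_j}{dt}=\frac{\ka_s}{1+\ka\la X,N\ra}.
\]
The knuckle reaches the origin at time $T$ or $t_1$, so it satisfies $|X|\le C\omega^2\sqrt\sigma$. The remaining claims follow by integrating along the sheet.
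\end{proof}

The \emph{wedge} of finger $j$ is the thin sector between the two rays from the origin which are parallel to its half-sheets at the knuckles. Its opening is $|\delta_j|$.

\begin{definition}
Finger $j$ is \emph{conical} if $|d\theta_{j-1}/d\tau|+|d\theta_j/d\tau|=o(Y_j^{-2})$ and the following hold for each fixed $\e>0$. For $\sqrt\sigma\le r\le L_j$, its points with $|X|=r$ lie within $o(Y_j^{-2})r$ of the wedge. For $r\le(1-\e)L_j$, each of them lies within $o(Y_j^{-2})r$ of its own ray.
\end{definition}

\begin{prop}\label{prop-cone}
A finger with $Y_j\le R^2$ is conical. A conical finger satisfies $\delta_j=(2\pi+o(1))Y_j^{-2}$. Every finger satisfies
\begin{equation}\label{eq-delta}
\delta_j=2\pi Y_j^{-2}+o(R^{-2}).
\end{equation}
\end{prop}

\begin{proof}
We first prove the two distance bounds with error $R^{-5}r$, for all $r\le\min\{L_j,R^2\sqrt\sigma\}$. This gives the first claim. Let $d=10r/R$. If $d\le\sqrt\sigma$, we are in the core. Otherwise let $t'=T-d^2$. Then $\tau-\tau'\le C\log R$, and the core at time $t'$ contains $B_{2r}$. By Proposition \ref{prop-core}, at time $t'$ the two half-sheets in $B_{2r}$ lie within $R^{-6}r$ of the rays of time $t$.

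Linear functions solve $\square f=0$. Apply Lemma \ref{lem-barrier} on each half-sheet, with $h=\e r/2$, to the signed distance from its line. Apply it on the whole finger, with $h=r/2$, to the linear functions which are nonpositive on the wedge. The additional error is $Cre^{-\e R/40}$, as required.

Next, $dA_j/dt=-\int\ka\,ds+o(1)=-e_j\pi+o(1)$, because the boundary terms at the knuckles are $O(|X|^2|\ka_s|)$. Also $A_j\to0$ for a collapsing chain, and $e_jA_j=\pi\sigma$ at time $t_1$ for a prepared chain. Hence
\[
(\pi+o(1))\sigma=e_jA_j=\int_{\sqrt\sigma}^{L_j}e_j\Delta_j(r)\,r\,dr+o(\sigma).
\]
For a conical finger, the integral equals $\frac12\delta_jL_j^2(1+O(\e))+o(\sigma)$ by Lemma \ref{lem-parallel}. This proves the second claim.

It remains to prove \eqref{eq-delta} when $Y_j>R^2$. In a prepared chain this is part of (B2). In a collapsing chain, consider for fixed $r\ge2\sqrt\sigma$ the area
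\[
\int_r^{L_j}\Delta_j(r')\,r'\,dr'=\frac12\int_{\text{finger }j}(|X|^2-r^2)_+\,d\phi .
\]
Its time derivative is $-\int_{\{|X|>r\}}\ka\,ds$, and it vanishes once $L_j<r$. So its modulus is at most $\Lambda\sigma$. Subtracting its values for $r=2\sqrt\sigma$ and $r=\frac12R^2\sqrt\sigma$, and using the first paragraph, we get $\delta_j=O(R^{-4})$.
\end{proof}

\begin{corollary}\label{cor-R}
We have $R\le Y_{\min}\le CR$.
\end{corollary}

\begin{proof}
For prepared chains, apply (B1) and \eqref{eq-delta} to a taut finger. For a collapsing chain, let $\tau_c$ attain the infimum which defines $R(\tau)$. By \eqref{eq-slow}, $\tau_c\to\infty$ as $\tau\to\infty$. We have $R(\tau_c)=Y_{\min}(\tau_c)$, and $R^2$ grows with slope $\frac1{100}$ as we move from $\tau_c$ to $\tau$. So $\max_j\delta_j$ changes by at most $C\omega(\tau_c)$ between these times. By \eqref{eq-delta},
\[
\max_j\delta_j(\tau)\ge(2\pi-o(1))R(\tau_c)^{-2}\ge(2\pi-o(1))R(\tau)^{-2}.
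\]
Another use of \eqref{eq-delta} finishes the proof.
\end{proof}

\section{Convergence to Translator}\label{sec-J}

On a convex arc, the curvature as a function of the angle satisfies \cite{GH}
\begin{equation}\label{eq-theta}
\ka_t=\ka^2(\ka_{\theta\theta}+\ka),
\end{equation}
and $\int\sin\theta/\ka\,d\theta$ is the vertical width of the arc. The next lemma localizes the argument of \cite{CCD}. We remove the boundary terms by applying $J$ to a lower barrier with constant boundary values.

\begin{lemma}\label{lem-J}
For every $\e>0$ there are $S<\infty$ and $\e_1\in(0,\e)$ with the following property. Let $I=[\e_1,\pi-\e_1]$, and let $\ka>0$ solve \eqref{eq-theta} on $I\times[0,S]$ with
\[
\int_I\frac{\sin\theta}{\ka(\theta,0)}\,d\theta\le\pi+\e_1 .
\]
Then $\ka(\theta,S)\ge\sin\theta-\e$ on $I$.
\end{lemma}

\begin{proof}
Let $\mu=\pi/|I|$ and $\psi=\cos\mu(\theta-\frac\pi2)\le\sin\theta$. Choose a constant $0<c_0<\min\{\min\ka,\,S\sin\e_1,\,S^{-2}\}$. Choose a smooth $k_0$, equal to $c_0$ on $\p I$, such that
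\[
c_0\le k_0\le\min\{\ka(\cdot,0),S\sin\theta\},\qquad\int_I\frac\psi{k_0}\le\pi+\e_1+\frac5S .
\]
Let $k$ solve \eqref{eq-theta} with initial value $k_0$ and boundary value $c_0$. By comparison, $c_0\le k\le\min\{\ka,S\sin\theta\}$ on $I\times[0,S]$. Moreover,
\[
\frac d{dt}\int_I\frac\psi k=\mu^2\int_I\psi(k-c_0)-\int_I\psi k\le2(\mu^2-1)S .
\]
So if $\e_1$ is small in terms of $S$, then $\int_I\psi/k\le\pi+6/S$ at time $S$.

Let $J=\int_Ik_\theta^2-k^2$. Integration by parts gives
\[
J'=-2\int_I\frac{k_t^2}{k^2},\qquad J=-\int_I(k-c_0)\frac{k_t}{k^2}-c_0\int_Ik\le\int_I\frac{|k_t|}k .
\]
Thus $J'\le-\frac2\pi J^2$ while $J>0$, and so $J(S)\le\pi/2S$.

At time $S$, write $k-c_0=\alpha\psi+\tilde k$, with $\tilde k$ orthogonal to $\psi$. The second Dirichlet eigenvalue of $I$ exceeds $4$. Hence
\[
\frac34\int_I\tilde k_\theta^2\le J+2\pi c_0S\le\frac CS ,
\]
and $|k-\alpha\psi|\le CS^{-1/2}$. Together with $\int_I\psi/k\le\pi+6/S$, this forces $\alpha\ge1-\e/4$ when $S$ is large and $\e_1$ is small. Since $\ka\ge k$, the lemma follows.
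\end{proof}

In the rest of this section we consider a conical finger and drop its index. We take the bisector of its wedge as the positive $x$-axis, and we reflect so that $e_j=1$. By Lemma \ref{lem-sheet} and conicality, the head begins with $\theta=o(1)$ and ends with $\theta=\pi+o(1)$.

\begin{lemma}\label{lem-convex}
Fix $\e>0$. For large $\tau$, the head consists of an arc with $|\theta|\le\e$, an arc with $\ka>0$ on which $\theta$ increases from $\e$ to $\pi-\e$, and an arc with $|\theta-\pi|\le\e$.
\end{lemma}

\begin{proof}
For a prepared chain, let $|\sin\theta'|\ge\sin(\e/2)$. The function $\sin(\theta-\theta')$ initially has $n$ zeros on the chain, and it does not vanish at the ends. At all later times it has a zero in each finger. By Sturm's theorem, each finger has exactly one zero and this zero is simple. The claim follows.

For a collapsing chain, it suffices to show that $\ka\sin\theta>0$ at the points of the head with $|\sin\theta|\ge\sin\e$. Suppose that this fails at points $p_i$ and times $t_i\to T$. By symmetry, assume that $\sin\theta>0$ and $\ka\le0$ there. The zeros of $\ka$ are eventually simple and constant in number. So we may assume that all $p_i$ lie on the same evolving maximal arc with $\ka\le0$.

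Either this arc is the whole curve, or its range of tangent angles is an interval which strictly shrinks in time. Pass to a subsequence along which the tangent angles at $p_i$ converge in a fixed frame. The limiting angle is then attained on the arc along a smooth path $p(t)$ with $\ka<0$. On this path $N$ is constant and $\frac d{dt}\la X,N\ra=\ka<0$.

The tangent turns by $o(1)$ between $p_i$ and $p(t_i)$, so $p(t_i)$ lies in the head. Hence $\la X,N\ra\to0$ along the path, and therefore $\la X,N\ra>0$. But at $p(t_i)$ we have $\la X,N\ra=-|X|(\sin\theta+o(1))<0$, a contradiction.
\end{proof}

\begin{theorem}[Asymptotics of a head]\label{thm-tip}
Suppose that a finger is conical during $[t-3\sigma,t]$, and let $v=L/2\sigma$. Then its head at time $t$, centered at the tip and scaled by $v$, converges locally smoothly to the Grim Reaper $\ka=\sin\theta$. The maximum of $|\ka|$ on the finger is $(1+o(1))v$.
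\end{theorem}

\begin{proof}
By Proposition \ref{prop-cone}, $\delta$ and $Y$ are constant up to factors $1+o(1)$ on the given interval. Put $w=\pi/v=(1+o(1))\delta L$, and note that $w^2=o(\sigma)$.

At time $t'$, the head lies in a horizontal strip of width $(1+o(1))w\sqrt{\sigma'/\sigma}$. Apply Lemma \ref{lem-J}, after scaling, to the convex arc of Lemma \ref{lem-convex}. For $t'\in[t-2\sigma,t]$ we obtain, locally uniformly on $(0,\pi)$,
\begin{equation}\label{eq-lower}
\ka(\theta,t')\ge(1-o(1))\,v\sqrt{\sigma/\sigma'}\,\sin\theta .
\end{equation}
In particular, the largest value $\xi(t')$ of $x$ on the finger satisfies $-\xi'\ge2/w$ on $[t-\sigma,t]$.

We next show that the head fills out its strip. Consider the upper branch, from the circle $|X|=L(t)/2$ to the point with a vertical tangent. On it, $f=\frac12\delta(t)x-y$ satisfies $\square f=0$ and $f\le2w$ during $[t-\sigma,t]$. The function
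\[
\Psi=2w\exp\Big(\frac{x-\xi(t)}w+\frac{t'-t}{w^2}\Big)
\]
satisfies $\square\Psi\ge0$. At the vertical point, $\Psi\ge2w$ by the bound on $\xi'$. On the circle, $f=o(w)$.

At time $t'=t-\sigma$ we have $\Psi\ge2w$ for $x\ge\xi(t)+\sigma/w$. The other points lie at least $\sigma/w=L/2\pi$ behind $\xi(t')$, so $f=o(w)$ there by conicality. The maximum principle gives, at time $t$,
\[
f\le o(w)+2we^{(x-\xi)/w}.
\]
The same estimate holds on the lower branch.

Thus on the line $x=\xi-Kw$ the two branches are at least $(1-4e^{-K}-o(1))w$ apart. To the right of this line, the arcs with $|\sin\theta|\le\sin\e$ have total vertical width at most $2Kw\tan\e$. Hence
\[
\lim_{\e\to0}\ \liminf\int_\e^{\pi-\e}\frac{v\sin\theta}\ka\,d\theta\ge\pi .
\]
By \eqref{eq-lower} the integrand is at most $1+o(1)$, so it tends to $1$ in $L^1_{\rm loc}(0,\pi)$. This is $C^1_{\rm loc}$ convergence to the Grim Reaper. It holds at all times in $[t-w^2,t]$, when these arcs are graphs over common intervals of the $y$-axis. Interior estimates upgrade it to smooth convergence.

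Finally, consider a point of the head with $|\sin\theta|\le\e$. Within distance $w$ of it, and during $[t-w^2,t]$, its branch is a graph of slope at most $C\e$. So $|\ka|\le C\e v$ there. Outside the head, $|\ka|=o(\sigma^{-1/2})=o(v)$ by Lemma \ref{lem-sheet}.
\end{proof}

The theorem applies whenever $Y_j\le KR$ at time $t$ for a fixed $K$, provided that $\tau\ge\tau_0+2$ in the prepared case. Indeed, \eqref{eq-delta} and Proposition \ref{prop-core} then give $Y_j\le2KR$ on $[t-3\sigma,t]$.

\section{Interaction of the Loops}\label{sec-int}

Define the matrix $D$ by $(Da)_j=e_j(a_j-a_{j-1})$. Then
\[
(D^TG)_j=e_jG_j-e_{j+1}G_{j+1},
\]
where $G_0=G_{n+1}=0$ for an open chain. We write $\vec\theta=(\theta_j)$ and
\[
F_j=\frac{Y_j}{4\sqrt\pi}\,e^{-Y_j^2/4},\qquad F_{\max}=\max_jF_j .
\]

\begin{prop}[Law of motion]\label{prop-flux}
Let $\theta_j^0$ be constants with $\theta_j^0-\theta_{j-1}^0=e_j\pi$. Suppose that $|\theta_j-\theta_j^0|\le\frac1{10}$ on $[\tau,\tau']$ for all $j$, and let $G=\int_\tau^{\tau'}F$. Then, uniformly in $\tau'$,
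\begin{equation}\label{eq-flux}
\vec\theta(\tau)-\vec\theta(\tau')=D^TG+o(|G|)+O\big(\omega(\tau)^{1/2}+\omega(\tau')^{1/2}\big).
\end{equation}
\end{prop}

\begin{proof}
For an open chain we insert in all integrals a fixed cut-off function supported in $B_{r_0}$. This causes errors $O(e^{-c/\sigma})$, which we omit. For a prepared chain we may assume $\tau\ge\tau_0+2$, since the first two units of time contribute $O(\omega)$ to both sides.

By Proposition \ref{prop-core}, each sheet has $\int\rho\,ds=1+O(\omega)$. So \eqref{eq-huisken} with $f=1$ gives
\begin{equation}\label{eq-diss}
\iint(\ka-\ka_*)^2\rho\,ds\,dt\le C\bar\omega,\qquad\bar\omega=\omega(\tau)+\omega(\tau').
\end{equation}

Let $\varphi$ be smooth and odd, with $\varphi(u)=u$ for $|u|\le\frac12$ and $\varphi(u)=0$ for $|u|\ge2$. Put $f=\varphi(\theta-\theta_j^0)$ on the arc between the knuckles $j-1$ and $j+1$, or up to the end of the chain, and $f=0$ elsewhere. Then $f$ is smooth, and
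\[
\square f=-\varphi''\ka^2,\qquad\int f\rho\,ds=\theta_j-\theta_j^0+O(\omega).
\]
We use \eqref{eq-huisken}, \eqref{eq-diss} and $|\ka^2-\ka_*^2|\le\bar\omega^{1/2}\ka_*^2+2\bar\omega^{-1/2}(\ka-\ka_*)^2$. It then suffices to show that
\begin{equation}\label{eq-flux2}
\sigma\int\varphi''\ka_*^2\rho\,ds=e_jF_j-e_{j+1}F_{j+1}+o(F_{\max}),
\end{equation}
and that the same integral with $|\varphi''|$ is $O(F_{\max})$.

Consider an adjacent finger $i$ with $Y_i\le3Y_{\min}$. The support of $\varphi''$ meets it only in a compact part of the Grim Reaper of Theorem \ref{thm-tip}. In the coordinates of that theorem, on this part
\[
\ka,\ \ka_*=(1+o(1))\,v\sin\theta,\qquad x=\xi+v^{-1}(\log\sin\theta+o(1)).
\]
Since $v=L_i/2\sigma$, the second formula gives $\rho=(1+o(1))\rho_{\rm tip}/\sin\theta$. Therefore
\begin{equation}\label{eq-density}
\sigma\ka_*^2\rho\,ds=(1+o(1))\,\sigma v\rho_{\rm tip}\,|d\theta|=(1+o(1))\,F_i\,|d\theta| .
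\end{equation}
The integral of $\varphi''\,|d\theta|$ is $e_j$ over finger $j$ and $-e_{j+1}$ over finger $j+1$. This produces the main terms in \eqref{eq-flux2}.

Now consider a finger with $Y_i>3Y_{\min}$, or an end of the chain. By Lemma \ref{lem-sheet}, Proposition \ref{prop-core} and Corollary \ref{cor-R}, its angle is within $o(1)$ of the angle at the corresponding knuckle wherever $z\le4Y_{\min}^2$. So $\varphi''=0$ there. The remaining integral is $O(e^{-Y_{\min}^2/2})=o(F_{\max})$, and also $F_i=o(F_{\max})$.
\end{proof}

A closed collapsing chain cannot have all its signs $e_j$ equal. Otherwise $\sum_j\delta_j$ would be a multiple of $\pi$ tending to zero, whereas it is positive by \eqref{eq-delta} and Corollary \ref{cor-R}.

If $DD^TG=0$, then $D^TG=0$ and $e_jG_j$ is independent of $j$. For $G\ge0$, this forces $G=0$ on an open chain and on a closed chain with both signs. Hence, for all the chains under consideration,
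\begin{equation}\label{eq-coercive}
|DD^TG|\ge c|G|\qquad\text{whenever }G\ge0 .
\end{equation}

Inequalities between vectors are understood componentwise. Define
\[
\mathcal K=\big\{D^Tg:\ g\ge0,\ \ DD^Tg\le1,\ \ (DD^Tg)_j=1\text{ whenever }g_j>0\big\}.
\]
This set is finite. Indeed, $D^Tg$ is the point of least norm in the affine space $\{b:(Db)_j=1\text{ whenever }g_j>0\}$.

\begin{theorem}\label{thm-limit}
For every collapsing chain satisfying \eqref{eq-slow}, there is $b\in\mathcal K$ such that $4\ell/Y_j^2\to(Db)_j$ for all $j$.
\end{theorem}

\begin{proof}
\emph{Step 1: reduction to an ODE.} Apply $D$ to \eqref{eq-flux} and use \eqref{eq-delta} and \eqref{eq-coercive}. We get $|G|\le C(R(\tau)^{-2}+R(\tau')^{-2})=o(1)$. So $\vec\theta$ changes by $o(1)$ on every late interval to which Proposition \ref{prop-flux} applies. By continuity, it applies on $[\tau,\infty)$ for large $\tau$.

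Set $G(\tau)=\int_\tau^\infty F$, $a=D^TG$ and $m=\max_j(Da)_j$. Letting $\tau'\to\infty$, we obtain
\begin{equation}\label{eq-ode}
\frac{da}{d\tau}=-D^TF,\qquad(Da)_j=2\pi Y_j^{-2}+o(m),\qquad|G|\le Cm .
\end{equation}

\emph{Step 2: $m\le(1+o(1))\pi/2\ell$.} Let $\Pi$ be the point nearest to $a$ in the convex set $\{a':Da'\le\pi/2\ell\}$, and let $h=|a-\Pi|$. Note that $|\Pi|,h\le|a|\le Cm$.

Suppose that $h\ge\e/\ell$. The point $\pi a/2\ell m$ lies in the set, so $h\le C(m-\pi/2\ell)$. Hence $\pi/2\ell\le(1-2c)m$ for some $c=c(\e)>0$. By \eqref{eq-ode}, $F_{\max}\ge\tau^{-1+c}$.

The indices with $(Da)_j\ge(1-c)m$ satisfy $(Da-D\Pi)_j\ge cm$, and they include the index at which $F_{\max}$ is attained. All other indices have $F_j=o(F_{\max})$. Therefore
\[
\Big\la a-\Pi,\frac{da}{d\tau}\Big\ra=-\sum_jF_j(Da-D\Pi)_j\le-\frac c2\,mF_{\max}.
\]
Allowing for the motion of the set, we get $dh/d\tau\le-c'\tau^{-1+c}+C/\tau\ell$ whenever $h\ge\e/\ell$. So eventually $h\le\e/\ell$. Since $m\le\pi/2\ell+Ch$, the claim follows.

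\emph{Step 3: convergence.} Let a dot denote the derivative with respect to $u=\log\ell$. Put
\[
g=\frac{2\ell}\pi G,\qquad b=D^Tg,\qquad\gamma=Db,\qquad\nu=\frac2\pi\tau\ell^2F .
\]
Then $g$ is bounded, $\gamma\le1+o(1)$ and $\gamma_j=4\ell/Y_j^2+o(1)$. Also $\dot g=g-\nu$, so $\int_u^{u+1}|\nu|\le C$. For each $\e>0$, the formula for $F_j$ gives
\begin{equation}\label{eq-switch}
\nu_j\le\tau^{-c(\e)}\ \text{ if }\gamma_j\le1-\e,\qquad\nu_j\ge\tau^{c(\e)}\ \text{ if }\gamma_j\ge1+\e .
\end{equation}

Define
\[
E=\sum_jg_j(1-\gamma_j)\ge-o(1),\qquad P=2\sum_jg_j-|b|^2=|b|^2+2E .
\]
A direct computation gives $\dot P=2E-2\sum_j\nu_j(1-\gamma_j)$. By \eqref{eq-switch},
\begin{equation}\label{eq-P}
P(u')-P(u)=2\int_u^{u'}E+o(1)\qquad\text{for }0\le u'-u\le1 .
\end{equation}

When $E$ is small, $b$ is near $\mathcal K$ by compactness, and $P$ is near the finite set $\{|b'|^2:b'\in\mathcal K\}$. So $E\ge c$ while $P$ lies in a compact interval missing this set. By \eqref{eq-P}, $P$ cannot cross such an interval downwards at late times. Thus $P$ converges, and $\int_u^{u+1}E\to0$.

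Moreover, $\frac d{du}|b|^2=2|b|^2-2\sum_j\nu_j\gamma_j\le C$. Since $2E=P-|b|^2$, we get $E(u')\ge E(u)-C(u'-u)-o(1)$. Hence $E\to0$. The continuous path $b$ approaches the finite set $\mathcal K$, so it converges to one of its points.
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{thm-main}]
By Corollary \ref{cor-heads}, $\ka_{\max}$ is attained on one of finitely many heads. Each of them satisfies $Y_j^2\le C\ell$, so the limit $(Db)_j$ in Theorem \ref{thm-limit} is positive. By Theorem \ref{thm-tip}, on this head
\[
\frac{\sigma\max\ka^2}\ell=(1+o(1))\frac{Y_j^2}{4\ell}\longrightarrow\frac1{(Db)_j}.
\]
Write $b=D^Tg$ as in the definition of $\mathcal K$. If $g_j>0$, the limit is $1$. Otherwise, cut the chain at all fingers with $g_i=0$. On each piece the entries of $b$ have sum zero. Their sum from an inner index $i$ to the end of the piece is $e_ig_i$, and $b_i-b_{i-1}=e_i$. So each piece is a balanced walk.

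By Lemma \ref{lem-walk}, $b_{j-1},b_j\in\mathcal E$, and $(Db)_j=|b_j-b_{j-1}|\in(0,1]$. Thus every limit lies in $\mathcal S$, and so does the largest one.
\end{proof}

\section{Construction of the Examples}\label{sec-con}

We return to Section \ref{sec-prepared}. Put $\gamma^*=Db^*$ and $g_j^*=e_j\sum_{i\ge j}b_i^*$, so that $b^*=D^Tg^*$. For taut $j$ we have $g_j^*>0$ and $\gamma_j^*=1$. For slack $j$ we have $g^*_j=0$ and $\gamma_j^*<1$. In particular, $b^*\in\mathcal K$.

We first show that a prepared chain satisfies (B1)--(B3) with room to spare. For (B3), this is Proposition \ref{prop-core}.

\begin{lemma}\label{lem-stable}
If $\e_0$ is small, a prepared chain satisfies $\frac{2\ell}\pi(\theta_j-\theta_j^0)=b_j^*+o(1)$ and $4\ell/Y_j^2=\gamma_j^*+o(1)$.
\end{lemma}

\begin{proof}
Let
\[
b=\frac{2\ell}\pi\Big(\vec\theta(\tau_1)-\vec\theta^{\,0}+D^T\int_\tau^{\tau_1}F\Big),
\]
and define $u,\gamma,\nu$ as before. By \eqref{eq-flux}, \eqref{eq-coercive} and (B1), we have $\int_\tau^{\tau_1}|F|\le C/\ell$ and $b=\frac{2\ell}\pi(\vec\theta-\vec\theta^{\,0})+o(1)$. Thus $\gamma_j=4\ell/Y_j^2+o(1)$ and \eqref{eq-switch} holds. Also $\dot b=b-D^T\nu$ and $\int_u^{u+1}|\nu|\le C$.

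By (B1), the slack fingers have $F_j\le\tau^{-1-c}$. Only these fingers change the sum of $2\ell^{-1}b_j$ over a walk. So $\Phi=0$ implies that the sum of $b_j$ over each walk is $o(1)$. Consequently
\[
|b-b^*|\le C\sum_{\rm taut}|\gamma_j-1|+o(1).
\]
At time $t_0$ the right side is $o(1)$, by the choice of the initial lines.

Let $V=|b-b^*|$. Then
\[
\frac12\frac d{du}V^2=V^2+\sum_j(g_j^*-\nu_j)(\gamma_j-\gamma_j^*).
\]
The slack terms are $o(1)$. By \eqref{eq-switch}, each taut term is at most $-\frac12g_j^*|\gamma_j-1|+o(1)(1+\nu_j)$. Since $V\le C\e_0$, we obtain
\[
V^2(u')-V^2(u)\le-c\int_u^{u'}V+o(1)\qquad\text{for }0\le u'-u\le1 .
\]
Suppose that $V$ first reaches a fixed $\e>0$ at $u'$. Go back to the last time when $V=\e/2$, or by one unit if that time is earlier. In either case the inequality fails for large $\tau_0$. Hence $V=o(1)$.
\end{proof}

This improves (B1), and it improves (B2) for all fingers except the long one.

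\begin{lemma}\label{lem-long}
In a prepared chain the long finger is conical, and $\delta_n=\tau^{1-q+o(1)}$. The same holds, as $\tau\to\infty$, for a collapsing chain which satisfies {\rm(B1)}, {\rm(B2)} and $Y_{n-1}^2=(4q+o(1))\ell$.
\end{lemma}

\begin{proof}
In both cases $Y_{n-1}^2=(4q+o(1))\ell$. For the collapsing chain we take $\tau_1=\infty$. Fix a small $\e>0$. In the exponents below, $C$ depends only on $q$.

Apply \eqref{eq-gauss} with $\mu=1-\e$ on sheet $n-1$, in the region $z\le4(q-\e)\ell$. As in Proposition \ref{prop-core}, we obtain
\begin{equation}\label{eq-sharp}
\sqrt\sigma|\ka|\le C\exp\Big[(1-\e)\Big(\frac z4-(q-\e)\ell\Big)\Big].
\end{equation}
In particular, $\sqrt\sigma|\ka|\le\tau^{-q+C\e}$ near the knuckle.

Next consider the region $z\le\tau^\e$. On the half of sheet $n-1$ which belongs to the long finger, use the barrier
\[
C\sigma^{-1/2}\big(\tau^{-q+C\e}+e^{(z-\tau^\e)/8}\big).
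\]
On sheet $n$, use its second term alone. For $z\le\tau^\e/2$, we find that $\sqrt\sigma|\ka|\le\tau^{-q+C\e}$ on the former arc and $\sqrt\sigma|\ka|\le Ce^{-\tau^\e/16}$ on the latter. So both knuckles lie within $\tau^{-q+C\e}\sqrt\sigma$ of the origin, and
\begin{equation}\label{eq-drift}
|d\theta_{n-1}/d\tau|\le\tau^{-q+C\e},\qquad|d\theta_n/d\tau|\le\tau^{-2q}.
\end{equation}

Now repeat the first part of the proof of Proposition \ref{prop-cone}, with $d=r\tau^{-\e/4}$ and $r\le L_n$. It gives the two distance bounds with error $\tau^{-q+C\e}r$. By (B2) this is $o(Y_n^{-2})r$, so the finger is conical. Since $\delta_n=\theta_{n-1}-\theta_n-\pi$, integrating \eqref{eq-drift} from $\tau_1$ gives $\delta_n\le\tau^{1-q+C\e}$.

For the lower bound, let $\varphi$ be smooth and convex, with $\varphi(u)=0$ for $u\le-\frac32$ and $\varphi(u)=u+1$ for $u\ge-\frac12$. Put $f=\varphi(\theta-\theta_{n-1}^0)\ge0$ between the knuckles $n-2$ and $n$, and $f=0$ elsewhere. By \eqref{eq-huisken}, $\int f\rho\,ds$ is nonincreasing. For $\tau\ge\tau_0+2$, Theorem \ref{thm-tip} and \eqref{eq-density} on finger $n-1$ give
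\[
\frac d{d\tau}\int f\rho\,ds\le-\sigma\int\varphi''\ka^2\rho\,ds\le-cF_{n-1}\le-\tau^{-q-\e}.
\]

The region $z\ge4(q-2\e)\ell$ contributes $O(\tau^{-q+C\e})$ to $\int f\rho\,ds$. In the remaining region, $f$ vanishes except on sheet $n-1$. There \eqref{eq-sharp} gives $\sqrt\sigma|\ka|\le\tau^{-\e/2}$, and the product of the bound \eqref{eq-sharp} with $e^{-z/4}$ is at most $\tau^{-q+C\e}$. Integrating from the knuckle, we get
\[
\int f\rho\,ds=1+\theta_{n-1}-\theta_{n-1}^0+O(\tau^{-q+C\e}).
\]
Together with \eqref{eq-drift} and $\delta_n(\tau_1)=\tau_1^{1-q}$, this yields
\[
\delta_n(\tau)\ge\tau_1^{1-q}+\int_{\min\{\tau+2,\tau_1\}}^{\tau_1}(\tau')^{-q-\e}\,d\tau'-O(\tau^{-q+C\e})\ge c\,\tau^{1-q-\e}.
\]
As $\e$ is arbitrary, the proof is complete.
\end{proof}

By Proposition \ref{prop-cone}, it follows that $Y_n^2=\tau^{q-1+o(1)}$. We now fix $\tau_0$ so large that every prepared chain satisfies (B1)--(B3) with a definite margin.

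\begin{prop}\label{prop-exist}
There is a parameter $p$ such that $(p,t_1)$ is admissible for every $t_1<T$.
\end{prop}

\begin{proof}
Let $\mathcal U$ be the set of admissible pairs. It is relatively open, by continuous dependence and Sturm's theorem, and $\Phi$ is continuous on it.

Let $(p_i,t_i)\in\mathcal U$ be zeros of $\Phi$ with $t_i\to t_1\le T$. By the estimates at time $t_0$, a subsequence of $p_i$ converges to a parameter $p$ for which the construction is possible. We claim that the flow of $p$ has no singular time $t_*$ with $t_*\le t_1$ and $t_*<T$.

Before such a time, the flow inherits all our estimates. In particular its curvature is bounded outside the sets $\{|X|\ge\frac34L_j\}$ in the heads. On a head, consider the ratio of the chord to the arc between two points. It is bounded below at time $t_0$. It is also bounded below on $[t_0,t_*)$ when one of the points is an end of the head. Indeed, for $|X|\le\frac34L_j$ the two branches are graphs of small slope at distance at least $c\,\delta_jL_j$ from each other.

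Huisken's distance comparison \cite{H2} states that this ratio does not decrease at an interior local minimum. So the ratio is bounded below on each head up to time $t_*$.

On the other hand, Corollary \ref{cor-heads}, applied at the singular time $t_*$, provides a collapsing finger. It must lie inside one of the heads. Its knuckles are $o(\sqrt{t_*-t})$ apart, while its length is much larger than $\sqrt{t_*-t}$. This contradiction proves the claim.

Since (B1)--(B3) hold with a margin, the limit $(p,t')$ is admissible for all $t'\le t_1$ with $t'<T$. Thus, for every $t_2<T$, the zero set of $\Phi$ in $\mathcal U\cap\{t_1\le t_2\}$ is compact. By homotopy invariance, the degree of $\Phi(\cdot,t_1)$ on the slices of $\mathcal U$ does not depend on $t_1$.

At $t_1=t_0$, the equation $\Phi=0$ determines first $\zeta$, then $c=0$, and then each $L_j$, because $A_j$ is a nonzero multiple of $L_j^2$. This unique zero is admissible and nondegenerate. So the degree is $\pm1$, and there is a zero for every $t_1<T$. Letting $t_1\to T$ and using the claim again, we obtain $p$.
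\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{thm-main}, and of Theorem \ref{thm-rates}]
The flow of Proposition \ref{prop-exist} is closed, and it is smooth on $(t_0,T)$. By (B2), its $n$ fingers collapse at the origin with $Y_j\to\infty$. So $T$ is a Type II singular time. The chain satisfies \eqref{eq-slow}, by (B1) and \eqref{eq-delta}.

By Theorem \ref{thm-limit}, $4\ell/Y_j^2\to(Db)_j$ for some $b\in\mathcal K$, and $|Db-\gamma^*|\le C\e_0$ by (B1). Since $\mathcal K$ is finite and contains $b^*$, we have $Db=\gamma^*$ if $\e_0$ was chosen small.

If there is no long finger, Theorem \ref{thm-tip} gives
\[
\lim_{t\to T}\frac{\sigma\ka_{\max}^2}\ell=\frac1{\min_j\gamma_j^*}.
\]
The single walk $(-\frac12,\frac12)$ gives the value $1$. A walk ending at $\lambda$, followed by a walk starting at $\lambda'$, gives $|\lambda-\lambda'|^{-1}$. This completes the proof of Theorem \ref{thm-main}.

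If there is a long finger, then $\gamma_{n-1}^*=\lambda=1/q$. By Lemma \ref{lem-long}, the long finger is conical and $Y_n^2=\tau^{q-1+o(1)}$. Theorem \ref{thm-tip} now gives
\[
\ka_{\max}=(1+o(1))\frac{Y_n}{2\sqrt\sigma}=\sigma^{-1/2}\,\tau^{(q-1)/2+o(1)} .
\]
This proves Theorem \ref{thm-rates}.
\end{proof}

\end{document}
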